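\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\newcommand{\g}{\gamma}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\tu}{\mathbf}
\let\leq=\leqslant
\let\geq=\geqslant
\numberwithin{equation}{section}

\begin{document}
\title{Compact Engel groups satisfy an Engel identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In an Engel group the commutator $[...[[x,y],y],\dots ,y]$ becomes trivial once $y$ is repeated sufficiently many times. It is proved that in a compact (Hausdorff) Engel group the number of repetitions can be chosen independently of $x$ and $y$. In fact, for every $d$ the $d$-generator subgroups are nilpotent of bounded class. Consequently, a compact group with countable Engel sinks is finite-by-($k$-Engel) for some $k$. It is also proved that a compact group has an open subgroup satisfying an Engel identity if and only if the probability that $n$ random elements generate a nilpotent subgroup decays at most exponentially in $n$. The method gives a short new proof of the recent theorem of Peng and Yang that compact periodic groups have finite exponent.
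\end{abstract}
\maketitle

\section{Introduction}

For elements $x,y$ of a group put $[x,{}_0y]=x$ and $[x,{}_{k+1}y]=[[x,{}_ky],y]$. A group is an \emph{Engel group} if to each pair $x,y$ there corresponds a number $k$ with $[x,{}_ky]=1$. It is a \emph{$k$-Engel group} if one number $k$ serves all pairs. For compact groups, which are always assumed to be Hausdorff, the basic result is due to Wilson and Zelmanov in the profinite case and to Medvedev in general.

\begin{theorem}[{\cite{wi-ze,med}}]\label{t-wzm}
Every compact Engel group is locally nilpotent.
\end{theorem}

This theorem leaves open whether $k$ can be chosen uniformly. The parallel question for periodic groups, whether a compact periodic group has finite exponent, is an old problem recorded by Hewitt and Ross \cite[(28.23)(b)]{he-ro}. Local finiteness of such groups was established by Wilson \cite{wil83} and Zelmanov \cite{ze92}, but finiteness of the exponent was obtained only in a recent preprint of Peng and Yang \cite{pe-ya}.

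The main result of this paper answers the Engel question. Call a group \emph{uniformly locally nilpotent} if for every $d$ there is a number $k$ such that all its $d$-generator subgroups are nilpotent of class at most $k$.

\begin{theorem}\label{t-main}
Every compact Engel group is uniformly locally nilpotent. In particular, it is a $k$-Engel group for some $k$.
\end{theorem}

Burns and Medvedev \cite{bu-me} showed that a locally nilpotent $k$-Engel group is both nilpotent-by-(finite exponent) and (finite exponent)-by-nilpotent. Thus every compact Engel group has these two properties. The theorem of Peng and Yang follows in a few lines from Theorem~\ref{t-main} and the results of \cite{wil83,ze92}; see Corollary~\ref{c-exp}.

Theorem~\ref{t-main} also strengthens every result whose conclusion is the local nilpotency of a compact group. Here is an example. A set is a \emph{right Engel sink} of an element $g\in G$ if, for each $x\in G$, it contains $[g,{}_kx]$ for all large $k$. A \emph{left Engel sink} is defined in the same way using $[x,{}_kg]$. Khukhro and Shumyatsky \cite{ks-left,ks-right} proved that a compact group is finite-by-(locally nilpotent) if all its elements have countable left Engel sinks, or if they all have countable right Engel sinks. We can now add that a single finite sink is reached after a bounded number of steps.

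\begin{corollary}\label{c-sink}
The following properties of a compact group $G$ are equivalent:
\begin{itemize}
\item[(a)] every element has a countable right Engel sink;
\item[(b)] every element has a countable left Engel sink;
\item[(c)] for some $k$ the commutators $[x,{}_ky]$, $x,y\in G$, generate a finite subgroup.
\end{itemize}
\end{corollary}

Our method does not need all finitely generated subgroups to be nilpotent. For a compact group $G$ let $P_n(G)$ denote the normalized Haar measure of the set of $n$-tuples that generate a nilpotent subgroup, of any class.

\begin{theorem}\label{t-prob}
A compact group $G$ has an open subgroup that is $k$-Engel for some $k$ if and only if there is $\e>0$ such that $P_n(G)\geq \e^n$ for all $n$.
\end{theorem}

The hypothesis involves arbitrarily long tuples. We do not settle the problem, discussed in \cite{htv}, of whether a pro-$p$ group must satisfy an identity when $[x,{}_ky]=1$ holds with positive probability.

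Both theorems are derived from a result on abstract groups.

\begin{definition*}
Let $n$ be even. A tuple $(y_1,\dots ,y_n)$ of elements of a group is \emph{of type $(c,C)$} if it generates a nilpotent subgroup of class at most $C$, and each of the subgroups $\langle y_1,y_2\rangle ,\langle y_3,y_4\rangle ,\dots ,\langle y_{n-1},y_n\rangle$ has class at most $c$.
\end{definition*}

\begin{theorem}\label{t-coset}
For every $c$ there is an even number $n=n(c)$ with the following property. Suppose that $G=\langle a_1,\dots ,a_n\rangle N$ is a finitely generated residually nilpotent group, where $N$ is a normal subgroup. If, for some $C$, all tuples in $a_1N\times \dots \times a_nN$ are of type $(c,C)$, then $G$ is nilpotent.
\end{theorem}

It is essential that $n$ does not depend on $C$. This allows us to apply the Baire Category Theorem twice, first to pairs and then to $n$-tuples.

The soluble case of Theorem~\ref{t-coset} is treated first, by counting complements. In the general case we pass to a minimal counterexample. There we construct a word in four blocks of variables whose value commutes with the values obtained by conjugating any three of the blocks independently. Such a word produces sandwiches in the Lie ring of a normal subgroup, and the Kostrikin--Zelmanov theorem \cite{ko-ze} gives a contradiction. Profinite groups are then handled by category and measure arguments, and compact groups by examining the action on the identity component.

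No result of \cite{pe-ya} is used, but three ideas from Section~2 of that paper are. These are the faithful action on abelian sections, the perturbation showing that centralizers of generic elements are nilpotent, and the stabilization of their nilpotency class. Our Lemmas~\ref{l-faith}, \ref{l-nilp} and~\ref{l-word} adapt them. Peng and Yang go on to construct and analyse finite-dimensional simple modular Lie algebras. Here that part is replaced by the four-block word and Proposition~\ref{pr-sand}. The general strategy of proving nilpotency by producing sandwiches comes from the work of Kostrikin and Zelmanov on the Restricted Burnside Problem; see \cite{ze17}.

\section{Preliminaries}

We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. Longer commutators in groups and Lie rings are left-normed. The subgroup $\langle X\rangle$ and the terms $\g_i(G)$ of the lower central series are understood in the abstract sense, even in a topological group.

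A group $\langle X\rangle$ has class at most $c$ exactly when all left-normed commutators of weight $c+1$ in elements of $X$ are trivial. Hence in a compact group the $n$-tuples generating a subgroup of class at most $c$ form a closed set. In particular, $P_n(G)$ is well defined.

If $N$ is a normal subgroup of $G$, a subset $a_1N\times\dots\times a_nN$ of $G^n$ is called a \emph{box modulo $N$}. If $G$ is profinite, every non-empty open subset of $G^n$ contains a box modulo an open normal subgroup.

\begin{theorem}[Baire]\label{t-baire}
If a non-empty compact Hausdorff space is covered by countably many closed sets, then one of them has an interior point.
\end{theorem}

\begin{theorem}[{\cite[15.5.3]{rob}}]\label{t-rob}
A finitely generated soluble group is nilpotent if all its finite quotients are nilpotent.
\end{theorem}

The Lie ring of a group $S$ is $L(S)=\bigoplus_i\g_i(S)/\g_{i+1}(S)$, with the product induced by group commutators. It is generated by $S/\g_2(S)$, and if $S$ is nilpotent, then $S$ and $L(S)$ have the same class. An element $a$ of a Lie ring $L$ is a \emph{sandwich} if
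$$
[a,x,a]=0\quad\text{and}\quad [a,x,y,a]=0\qquad\text{for all }x,y\in L.
$$

\begin{theorem}[Kostrikin and Zelmanov \cite{ko-ze}]\label{t-kz}
A Lie algebra over an arbitrary field that is generated by finitely many sandwiches is nilpotent.
\end{theorem}

We need this theorem in the following standard form.

\begin{corollary}\label{c-kz}
There is a function $\kappa$ such that every Lie ring generated by $d$ sandwiches is nilpotent of class at most $\kappa (d)$.
\end{corollary}

\begin{proof}
Let $\Lambda$ be the Lie ring on $d$ generators defined by the relations saying that the generators are sandwiches. It suffices to show that $\Lambda$ is nilpotent. It is graded by weight, its components $\Lambda_i$ are finitely generated abelian groups, and $\Lambda_{i+1}=[\Lambda_i,\Lambda_1]$. Since $\Lambda\otimes\mathbb Q$ is nilpotent, there is $q\geq 1$ such that $q\Lambda_i=0$ for all large $i$. Since $\Lambda/p\Lambda$ is nilpotent for each prime $p$ dividing $q$, we also have $\Lambda_i=q\Lambda_i$ for all large $i$.
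\end{proof}

The next lemma is a version of a well-known observation of G.~Higman.

\begin{lemma}\label{l-del}
Let $B_1,\dots ,B_m$ be subsets of a basis $B$ of a free group $\Phi$. Suppose that a word $w\in\Phi$ becomes trivial when the letters of any one of the sets $B_t$ are deleted. Then for every $k$ the word $w$ is congruent modulo $\g_k(\Phi)$ to a product of powers of commutators in elements of $B$, each of which involves a letter from every $B_t$.
\end{lemma}

\begin{proof}
We can assume that $B$ is finite. Modulo $\g_k(\Phi)$ the word $w$ has a unique expression as an ordered product of powers of basic commutators of weight less than $k$; see \cite[Theorem~11.2.4]{hall}. Deleting $B_t$ kills the basic commutators that involve a letter from $B_t$ and fixes the others. By uniqueness, the latter occur with exponent zero.
\end{proof}

\begin{lemma}\label{l-join}
Suppose that $G=U_0U_1\cup\dots\cup U_0U_m$, where the $U_i$ are subnormal uniformly locally nilpotent subgroups. Then $G$ is uniformly locally nilpotent.
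\end{lemma}

\begin{proof}
A group $U$ is uniformly locally nilpotent if and only if its Cartesian power $U^{\mathbb N}$ is locally nilpotent. The subgroups $U_i^{\mathbb N}$ are subnormal in $G^{\mathbb N}$, and $G^{\mathbb N}=U_0^{\mathbb N}U_1^{\mathbb N}\cdots U_m^{\mathbb N}$. Subnormal locally nilpotent subgroups lie in the Hirsch--Plotkin radical \cite[12.1.4]{rob}, so $G^{\mathbb N}$ is locally nilpotent.
\end{proof}

\section{Soluble groups}

For soluble groups two cosets are enough. The counting in the following proof goes back to Gasch\"utz.

\begin{proposition}\label{pr-sol}
Suppose that $G=\langle a_1,\dots ,a_n\rangle N$ is a finitely generated soluble group, where $N$ is normal and $n\geq 2$. If every tuple in $a_1N\times\dots\times a_nN$ generates a nilpotent subgroup, then $G$ is nilpotent.
\end{proposition}

\begin{proof}
The hypothesis passes to quotients. By Theorem~\ref{t-rob} we can assume that $G$ is a finite counterexample all of whose proper quotients are nilpotent. Then $G$ has trivial Frattini subgroup and a unique minimal normal subgroup $V$, which is an elementary abelian $p$-group. Consequently $V$ is the Fitting subgroup, $C_G(V)=V$, and $G/V$ is a $p'$-group. Since $G/N$ is nilpotent, $V\leq N$.

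The cosets $a_iN$ generate $G$. Hence the box contains a tuple $(y_1,\dots ,y_n)$ for which $T=\langle y_1,\dots ,y_n\rangle V$ is larger than $V$. Let bars denote images in $T/C_V(T)$. By coprime action, $\bar V\neq 1$ and $C_{\bar V}(\bar T)=1$.

For any $v_1,\dots ,v_n\in\bar V$ the subgroup $X=\langle \bar y_1v_1,\dots ,\bar y_nv_n\rangle$ is nilpotent, and $X\bar V=\bar T$. If $X\cap \bar V$ were non-trivial, it would contain a non-trivial element of $Z(X)$, and this element would lie in $C_{\bar V}(\bar T)$. So $X$ is a complement to $\bar V$. A complement meets each coset $\bar y_i\bar V$ in a single element, so we have found $|\bar V|^n$ different complements. But by the Schur--Zassenhaus theorem there are at most $|\bar V|$ of them.
\end{proof}

\begin{lemma}\label{l-unip}
For every $c$ there is a number $e=e(c)\geq 2$ with the following property. Let $V$ be an abelian normal subgroup of a group $G$, and let $a,b\in G$. If $\langle au,bv\rangle$ has class at most $c$ for all $u,v\in V$, then $[x,{}_ea]=1$ for all $x\in V$.
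\end{lemma}

\begin{proof}
Let $F$ be the free group on $\alpha,\beta,\xi$, and let $M$ be the normal closure of $\xi$. Let $\Gamma$ be the quotient of $F$ by the normal closure of $[M,M]$ and of all the subgroups $\g_{c+1}(\langle\alpha u,\beta v\rangle)$, where $u,v\in M$. The group $\Gamma$ is abelian-by-nilpotent, so it is nilpotent by Proposition~\ref{pr-sol}. Let $e\geq 2$ be a bound for its class. For any $x\in V$ the homomorphism $F\to G$ taking $\alpha,\beta,\xi$ to $a,b,x$ maps $M$ into $V$. Therefore it factors through $\Gamma$, and $[x,{}_ea]=1$.
\end{proof}

\section{Residually nilpotent groups}

We begin with a source of sandwiches, which is available in an arbitrary group.

\begin{proposition}\label{pr-sand}
Let $N$ be a normal subgroup of a group $G$, and let
\begin{equation}\label{e-f}
f(z_1,z_2,z_3,z_4)=g_1^{z_{t_1}}g_2^{z_{t_2}}\cdots g_m^{z_{t_m}},
\end{equation}
where $g_1,\dots ,g_m\in G$ and $t_1,\dots ,t_m\in\{1,2,3,4\}$ are fixed. Suppose that $g=f(1,1,1,1)$ belongs to $N$, and that $g$ commutes with $f(z_1,z_2,z_3,z_4)$ whenever all the $z_t$ lie in $N$ and at least one of them is trivial. Let $S$ be the normal closure of $g$ in $G$. Then the images in $S/\g_2(S)$ of all conjugates of $g$ are sandwiches of $L(S)$.
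\end{proposition}

\begin{proof}
Since $G$ acts on $L(S)$ by automorphisms, it is enough to consider $g$ itself. By linearity, we need to show that for $x\in\g_i(S)$ and $y\in\g_j(S)$,
\begin{equation}\label{e-sand}
[g,x,g]\in\g_{i+3}(S)\qquad\text{and}\qquad [g,x,y,g]\in\g_{i+j+3}(S).
\end{equation}
We start with the second inclusion.

Let $F$ be the free group on $\xi_1,\dots ,\xi_4,\eta_1,\dots ,\eta_4$. The normal closure $\Phi$ of $F$ in the free product $G*F$ is freely generated by the elements $\xi_t^h,\eta_t^h$, where $h\in G$. Define endomorphisms $\pi_1,\dots,\pi_4,\lambda,\rho$ of $G*F$ as follows:
\begin{itemize}
\item $\pi_t$ kills $\xi_t$ and $\eta_t$;
\item $\lambda$ kills $\xi_1,\dots ,\xi_4$;
\item $\rho$ kills $\eta_1,\dots ,\eta_4$.
\end{itemize}
Each of them fixes $G$ and the remaining generators of $F$. These endomorphisms are idempotent and commute with one another, and they act on $\Phi$ by deleting letters of the basis. The element
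$$
\f=f(\xi_1,\dots ,\xi_4)^{-1}\cdot g\cdot f(\eta_1,\dots ,\eta_4)^{-1}\cdot f(\xi_1\eta_1,\dots ,\xi_4\eta_4)
$$
lies in $\Phi$ and satisfies $\lambda(\f)=\rho(\f)=1$.

Put $\f_0=\f$ and $\f_t=\pi_t(\f_{t-1})^{-1}\f_{t-1}$ for $t=1,\dots ,4$. Then
\begin{equation}\label{e-dec}
\f=\pi_1(\f_0)\,\pi_2(\f_1)\,\pi_3(\f_2)\,\pi_4(\f_3)\cdot\f_4 ,
\end{equation}
and by induction $\f_t$ is killed by each of $\lambda,\rho,\pi_1,\dots ,\pi_t$.

Let $\sigma\colon G*F\to G$ be the homomorphism that fixes $G$ and takes every $\xi_t$ to $x$ and every $\eta_t$ to $y$. Note that $\sigma(\Phi)\leq S\leq N$. Since $f(z,z,z,z)=g^z$, we have
$$
\sigma(\f)=(g^x)^{-1}g\,(g^y)^{-1}g^{xy}=[g,x,y].
$$
Each factor $\pi_t(\f_{t-1})$ in \eqref{e-dec} is a product of elements $\pi(\f)^{\pm1}$, where $\pi$ is a composite of some of $\pi_1,\dots ,\pi_4$ that includes $\pi_t$. Its image under $\sigma$ is therefore a product of elements $f(z_1,\dots ,z_4)^{\pm1}$ with arguments in $N$ and with $z_t=1$. By hypothesis this image commutes with $g$. Hence
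$$
[g,x,y,g]=[\sigma(\f_4),g].
$$

By Lemma~\ref{l-del}, modulo $\g_{i+j+2}(\Phi)$ the element $\f_4$ is a product of powers of commutators in the basis, each of which involves a letter deleted by each of our six endomorphisms. Such a commutator has at least four entries, since $\pi_1,\dots ,\pi_4$ delete disjoint sets of letters. Under $\sigma$, one of its entries goes into $\g_i(S)$, another goes into $\g_j(S)$, and the remaining two or more go into $S$. Thus $\sigma(\f_4)\in\g_{i+j+2}(S)$, which proves the second inclusion in \eqref{e-sand}.

For the first inclusion, repeat the argument with $\f=g^{-1}f(\xi_1,\dots ,\xi_4)$, omitting the generators $\eta_t$ and the maps $\lambda,\rho$. Now $\sigma(\f)=[g,x]$, and $\f_4\in\g_4(\Phi)$ by Lemma~\ref{l-del}. Therefore $[g,x,g]=[\sigma(\f_4),g]\in\g_{4i+1}(S)\leq\g_{i+3}(S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-coset}]
Let $e=e(c)$ be given by Lemma~\ref{l-unip}, and put $n=4^e$. Suppose that $G$ satisfies the hypothesis and is not nilpotent. Then $\g_k(G)\neq\g_{k+1}(G)$ for all $k$.

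Consider the normal subgroups $R$ such that $\g_k(G)\not\leq R\g_{k+1}(G)$ for all $k$. This family is closed under unions of chains, because the groups $\g_k(G)/\g_{k+1}(G)$ are finitely generated. Choose a maximal member $R$ and replace $G$ by $G/R$. The hypothesis on the tuples is preserved, the lower central series is still strictly descending, and now for every normal subgroup $A\neq 1$ there is $k$ such that
\begin{equation}\label{e-just}
\g_k(G)\leq A\g_l(G)\qquad\text{for all }l.
\end{equation}
This cannot hold for $A=\bigcap_l\g_l(G)$, so $G$ is still residually nilpotent. Put $\Omega=a_1N\times\dots\times a_nN$.

\begin{lemma}\label{l-noab}
The group $G$ has no non-trivial soluble normal subgroups.
\end{lemma}

\begin{proof}
Otherwise there is an abelian normal subgroup $A\neq 1$. By \eqref{e-just}, the derived subgroup of $\g_k(G)$ lies in every $\g_l(G)$ and so is trivial. Then $G$ is soluble, and it is nilpotent by Proposition~\ref{pr-sol}, a contradiction.
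\end{proof}

By an \emph{abelian factor of $N$} we mean an abelian group $A/B$, where $B\leq A\leq N$ and both $A$ and $B$ are normal in $G$.

\begin{lemma}\label{l-faith}
An element of $N$ that centralizes all abelian factors of $N$ is trivial.
\end{lemma}

\begin{proof}
These elements form a normal subgroup $D$ of $G$. In the nilpotent group $\bar G=G/\g_l(G)$ choose $\bar A$ maximal among the abelian normal subgroups contained in $\bar D$. As a $G$-module, $\bar A$ is isomorphic to an abelian factor of $N$, so $\bar A\leq Z(\bar D)$. If $\bar A\neq\bar D$, then some $d\in\bar D\setminus\bar A$ is central in $\bar G$ modulo $\bar A$, and $\langle d\rangle\bar A$ contradicts the maximality of $\bar A$. Thus $\bar D$ is abelian for every $l$. Hence $D$ is abelian, and $D=1$ by Lemma~\ref{l-noab}.
\end{proof}

Let $m$ be the largest class of a subgroup generated by a tuple in $\Omega$, so that $1\leq m\leq C$. There is a left-normed commutator $s$ of weight $m$ in $n$ variables that is not identically trivial on $\Omega$. By the choice of $m$,
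\begin{equation}\label{e-central}
[s(\tu y),y_j]=1\qquad\text{for all }\tu y=(y_1,\dots ,y_n)\in\Omega\text{ and all }j.
\end{equation}
The word $s$ is not constant on $\Omega$. Otherwise its value would centralize all the cosets $a_jN$ and would be a non-trivial central element of $G$, contrary to Lemma~\ref{l-noab}.

For $\tu y\in\Omega$ and $J\subseteq\{1,\dots ,n\}$ define
$$
K(\tu y,J)=\big\langle s(\tu u)^{-1}s(\tu v)\;\big|\;\tu u,\tu v\in\Omega,\ u_j=v_j=y_j\text{ for all }j\in J\big\rangle .
$$
This is a subgroup of $N$, since all tuples in $\Omega$ coincide modulo $N$.

\begin{lemma}\label{l-nilp}
If $J\neq\varnothing$, then $K(\tu y,J)$ is nilpotent of class at most $e-1$.
\end{lemma}

\begin{proof}
Fix $j\in J$ and put $y=y_j$. By Lemma~\ref{l-faith} it suffices to show that $\g_e(K(\tu y,J))$ centralizes each abelian factor $V=A/B$ of $N$. We compute modulo $B$.

Let $h=s(\tu u)$, where $\tu u\in\Omega$ and $u_j=y$. Given $v\in V$, replace the entry $y$ of $\tu u$ by $yv$. The tuple stays in $\Omega$, and the value of $s$ becomes $hw$ for some $w\in V$. By \eqref{e-central} we have $hy=yh$ and $hw\cdot yv=yv\cdot hw$. It follows that $w^yv=v^hw$, that is, $[v,h]=[w,y]$. In additive notation, $V(h-1)\subseteq V(y-1)$. Since $h$ commutes with $y$, we obtain
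$$
V(y-1)^i(h-1)\subseteq V(y-1)^{i+1}\qquad\text{for all }i\geq 0 .
$$
Furthermore, $V(y-1)^e=0$ by Lemma~\ref{l-unip}, applied to $y_j$ and the entry paired with it in the definition of type $(c,C)$.

Thus $K(\tu y,J)$ acts trivially on the factors of a series of length $e$ in $V$. Then $V$ is annihilated by the $e$th power of the augmentation ideal of $K(\tu y,J)$, and so is centralized by $\g_e(K(\tu y,J))$.
\end{proof}

The bound in Lemma~\ref{l-nilp} does not involve $C$. This is what makes $4^e$ variables sufficient in the next step.

\begin{lemma}\label{l-word}
There is an expression $f$ of the form \eqref{e-f} that satisfies the hypothesis of Proposition~\ref{pr-sand} with $g\neq 1$.
\end{lemma}

\begin{proof}
For $1\leq r\leq n-1$ let $b(r)$ be the largest class of the groups $K(\tu y,J)$ with $\tu y\in\Omega$ and $|J|=r$. The function $b(r)$ is non-increasing, and $b(1)\leq e-1$. Since $s$ is not constant on $\Omega$, it takes different values on two tuples that differ in only one entry. Hence $b(n-1)\geq 1$. The $e$ numbers
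$$
b(1)\geq b(4)\geq\dots\geq b(4^{e-1})
$$
therefore lie in $\{1,\dots ,e-1\}$, and so $b(r)=b(4r)$ for some $r$. Denote this common value by $b$.

Choose $\tu y$ and $J$ with $|J|=4r$ such that $K(\tu y,J)$ has class exactly $b$. Then there are tuples $\tu u_1,\tu v_1,\dots ,\tu u_b,\tu v_b\in\Omega$, all agreeing with $\tu y$ on $J$, such that
$$
g=\big[s(\tu u_1)^{-1}s(\tu v_1),\ \dots ,\ s(\tu u_b)^{-1}s(\tu v_b)\big]\neq 1 .
$$
(For $b=1$ this means $g=s(\tu u_1)^{-1}s(\tu v_1)$.) Note that $g\in N$.

Partition $\{1,\dots ,n\}$ into sets $I_1,\dots ,I_4$ with $|I_t\cap J|=r$ for each $t$. For $\tu z=(z_1,\dots ,z_4)\in N^4$ and $\tu u\in\Omega$, let $\tu u^{\tu z}$ be the tuple obtained by conjugating by $z_t$ the entries with indices in $I_t$, for each $t$. Then $\tu u^{\tu z}\in\Omega$. Put
$$
f(\tu z)=\big[s(\tu u_1^{\tu z})^{-1}s(\tu v_1^{\tu z}),\ \dots ,\ s(\tu u_b^{\tu z})^{-1}s(\tu v_b^{\tu z})\big].
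$$
When expanded as a product of the entries of these tuples and their inverses, $f$ has the form \eqref{e-f}, and $f(1,1,1,1)=g$.

Suppose that $z_t=1$. Then all the tuples $\tu u_i^{\tu z},\tu v_i^{\tu z}$ agree with $\tu y$ on $I_t\cap J$, so $f(\tu z)$ belongs to $K=K(\tu y,I_t\cap J)$. The class of $K$ is at most $b(r)=b$, while $g\in\g_b(K)$. Hence $g$ is central in $K$ and commutes with $f(\tu z)$.
\end{proof}

We complete the proof of Theorem~\ref{t-coset}. Let $S$ be the normal closure of the element $g$ given by Lemma~\ref{l-word}. By Lemma~\ref{l-noab} we have $\g_2(S)\neq 1$. So by \eqref{e-just} there is $k$ such that $\g_k(G)\leq\g_2(S)\g_l(G)$ for all $l$. The image of $S$ in the finitely generated nilpotent group $G/\g_k(G)$ is generated by the images of finitely many, say $d$, conjugates of $g$.

Now let $\bar G=G/\g_l(G)$, where $l$ is arbitrary. Since $\g_k(\bar G)\leq\g_2(\bar S)$, the images of the same $d$ conjugates generate $\bar S/\g_2(\bar S)$, and hence generate $L(\bar S)$. The hypothesis of Proposition~\ref{pr-sand} is inherited by $\bar G$, so these generators are sandwiches. By Corollary~\ref{c-kz} the class of $\bar S$ is at most $\kappa(d)$. As $d$ does not depend on $l$, the subgroup $S$ is nilpotent. This contradicts Lemma~\ref{l-noab}.
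\end{proof}

We shall apply Theorem~\ref{t-coset} in a form that involves only finitely many tuples. Let $n=n(c)$. Let $F$ be the free group on $\alpha_1,\dots ,\alpha_n,\xi_1,\dots ,\xi_d$, and let $M$ be the normal closure of $\xi_1,\dots ,\xi_d$ in $F$. For a tuple of words $\tu w=(w_1,\dots ,w_n)\in M^n$, a group $G$, and tuples $\tu a\in G^n$, $\tu x\in G^d$, put
$$
\theta_{\tu w}(\tu a,\tu x)=\big(a_1w_1(\tu a,\tu x),\ \dots ,\ a_nw_n(\tu a,\tu x)\big).
$$
If the entries of $\tu x$ lie in a normal subgroup $N$, then $\tu a$ and $\theta_{\tu w}(\tu a,\tu x)$ belong to the same box modulo $N$.

\begin{corollary}\label{c-fin}
For any $c,C,d$ there are a number $k$ and a finite non-empty set $W\subset M^n$ with the following property. Let $G$ be a residually nilpotent group, $\tu a\in G^n$, and $\tu x\in G^d$. If $\theta_{\tu w}(\tu a,\tu x)$ is of type $(c,C)$ for every $\tu w\in W$, then $\langle a_1,\dots ,a_n,x_1,\dots ,x_d\rangle$ is nilpotent of class at most $k$.
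\end{corollary}

\begin{proof}
For $\tu w\in M^n$ let $R_{\tu w}$ be the smallest normal subgroup of $F$ modulo which $(\alpha_1w_1,\dots ,\alpha_nw_n)$ is of type $(c,C)$. Let $R$ be the product of all the $R_{\tu w}$. Theorem~\ref{t-coset} applies to the largest residually nilpotent quotient of $F/R$, with the image of $M$ in the role of $N$. Hence
$$
\g_{k+1}(F)\leq R\g_{k+2}(F)
$$
for some $k$. Since $\g_{k+1}(F)/\g_{k+2}(F)$ is finitely generated, $R$ can be replaced here by the product of the $R_{\tu w}$ over a finite set $W$. Under the hypothesis of the corollary, the subgroup $H=\langle a_1,\dots ,a_n,x_1,\dots ,x_d\rangle$ then satisfies $\g_{k+1}(H)=\g_{k+2}(H)$. As $H$ is residually nilpotent, $\g_{k+1}(H)=1$.
\end{proof}

\section{Profinite groups}

\begin{theorem}\label{t-prof}
Every profinite Engel group is uniformly locally nilpotent.
\end{theorem}

\begin{proof}
Such a group $G$ is locally nilpotent by Theorem~\ref{t-wzm}. Hence its finite quotients are nilpotent, and $G$ is residually nilpotent. We claim that every non-empty clopen subset $X$ of $G$ meets an open uniformly locally nilpotent subgroup.

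Every pair in $X\times X$ generates a nilpotent subgroup. By Theorem~\ref{t-baire} there are a number $c$ and non-empty clopen sets $X_1,X_2\subseteq X$ such that all pairs in $X_1\times X_2$ generate subgroups of class at most $c$. Put $n=n(c)$. Every tuple in $(X_1\times X_2)^{n/2}$ is of type $(c,C)$ for some $C$. By Theorem~\ref{t-baire} again, this set contains a box $a_1N\times\dots\times a_nN$, with $N$ open and normal, all of whose tuples are of type $(c,C)$ for one and the same $C$.

By Corollary~\ref{c-fin}, for each $d$ the subgroups $\langle a_1,\dots ,a_n,x_1,\dots ,x_d\rangle$ with $x_1,\dots ,x_d\in N$ have bounded class. Any $d$ elements of the open subgroup $U=\langle a_1,\dots ,a_n\rangle N$ lie in one of them. So $U$ is uniformly locally nilpotent, and it contains $a_1\in X$. The claim is proved.

In particular, $G$ has an open normal uniformly locally nilpotent subgroup $U_0$. Applying the claim to each coset of $U_0$, we obtain open uniformly locally nilpotent subgroups $U_1,\dots ,U_m$ with $G=U_0U_1\cup\dots\cup U_0U_m$. Open subgroups of a pronilpotent group are subnormal, so Lemma~\ref{l-join} completes the proof.
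\end{proof}

We now turn to the probabilistic statement. Normalized Haar measures are denoted by $\mu$. Let us call a compact group \emph{often nilpotent} if there is $\e>0$ such that $P_n(G)\geq\e^n$ for all $n$. This property clearly passes to continuous quotients.

\begin{lemma}\label{l-red}
An often nilpotent profinite group $G$ has an open pronilpotent subgroup that is often nilpotent.
\end{lemma}

\begin{proof}
For a continuous finite quotient $Q$ of $G$ we have
$$
\e^n\leq P_n(Q)\leq\sum_T|Q:T|^{-n},
$$
where $T$ runs over the nilpotent subgroups of $Q$. Letting $n\to\infty$, we see that some $T$ has index at most $1/\e$. Taking its core, we find that the index of the Fitting subgroup of $Q$ is bounded independently of $Q$. Choose $Q=G/N_0$ for which this index is largest, and let $H/N_0$ be the Fitting subgroup of $Q$. For every open normal subgroup $N\leq N_0$, the Fitting subgroup of $G/N$ is contained in $H/N$, and so equals $H/N$ by maximality. Thus $H$ is pronilpotent.

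Let $m=|G:H|$. Among any $mn+1$ elements $g_i$ of $G$, some $n+1$ lie in the same coset of $H$. For fixed indices $i_0<\dots<i_n$ and independent random $g_i$, the tuple $(g_{i_0}^{-1}g_{i_1},\dots ,g_{i_0}^{-1}g_{i_n})$ is uniformly distributed in $G^n$. Therefore
$$
\e^{mn+1}\leq P_{mn+1}(G)\leq\binom{mn+1}{n+1}m^{-n}P_n(H)\leq 2^{mn+1}P_n(H),
$$
whence $P_n(H)\geq(\e/2)^{(m+1)n}$.
\end{proof}

\begin{lemma}\label{l-type}
If a profinite group $G$ is often nilpotent, then for some $c$ and $C$ the $n(c)$-tuples of type $(c,C)$ form a set of positive measure.
\end{lemma}

\begin{proof}
Let $\delta_c$ be the measure of the set of pairs that generate a nilpotent subgroup of class greater than $c$. These sets decrease with $c$ and have empty intersection, so we can fix $c$ with $\delta_c<\e^2$. Put $r=n(c)/2$.

Regard a $2l$-tuple as a sequence of $l$ pairs. Consider the $2l$-tuples that generate a nilpotent subgroup and in which fewer than $r$ of these pairs generate subgroups of class at most $c$. Their measure is at most $\binom lr\delta_c^{\,l-r}$, which is less than $\e^{2l}\leq P_{2l}(G)$ for large $l$. So with positive probability a $2l$-tuple contains $r$ pairs that together form a tuple of type $(c,C)$ for some $C$. There are only countably many choices of $C$ and of the positions of these pairs, and the lemma follows.
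\end{proof}

\begin{theorem}\label{t-profprob}
An often nilpotent profinite group $G$ has an open subgroup that is $k$-Engel for some $k$.
\end{theorem}

\begin{proof}
By Lemma~\ref{l-red} we can assume that $G$ is pronilpotent. Let $c,C$ be given by Lemma~\ref{l-type}, let $n=n(c)$, and let $E\subseteq G^n$ be the closed set of tuples of type $(c,C)$. Take $k$ and $W$ from Corollary~\ref{c-fin} for $d=2$.

For an open normal subgroup $N$, let $E_N$ be the union of the boxes modulo $N$ that meet $E$. Since $E$ is compact and $\mu$ is regular, $\inf_N\mu(E_N)=\mu(E)>0$. Hence for some $N$ there is a box $\Omega$ modulo $N$ such that
$$
\mu(\Omega\setminus E)<\mu(\Omega)/|W|.
$$
We show that $N$ is $k$-Engel. Fix $\tu x=(x_1,x_2)\in N^2$.

For each $\tu w\in W$ the map $\tu a\mapsto\theta_{\tu w}(\tu a,\tu x)$ preserves the measure on $G^n$. Indeed, the elements $\alpha_1w_1,\dots ,\alpha_nw_n,\xi_1,\xi_2$ generate $F$ modulo $\g_2(F)$, and therefore modulo every $\g_l(F)$. So in any continuous finite quotient $Q$ of $G$, which is nilpotent, $\tu a$ can be recovered from $\tu x$ and $\theta_{\tu w}(\tu a,\tu x)$. Our map thus induces a permutation of each set $Q^n$, as required.

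This map also takes $\Omega$ into $\Omega$. Hence the set of $\tu a\in\Omega$ with $\theta_{\tu w}(\tu a,\tu x)\notin E$ has measure less than $\mu(\Omega)/|W|$. It follows that there is $\tu a\in\Omega$ such that $\theta_{\tu w}(\tu a,\tu x)\in E$ for all $\tu w\in W$. By Corollary~\ref{c-fin} we obtain $[x_1,{}_kx_2]=1$.
\end{proof}

\section{Compact groups}

Let $G_0$ denote the identity component of a compact group $G$, so that $G/G_0$ is profinite. One lemma reduces both main theorems to the previous section.

\begin{lemma}\label{l-conn}
If $G$ is a compact group with $P_2(G)>0$, then $C_G(G_0)$ is an open subgroup of index at most $P_2(G)^{-1/2}$.
\end{lemma}

\begin{proof}
First let $G$ be a Lie group, with Lie algebra $\mathfrak g$. For given $c$, the pairs in a component $aG_0\times bG_0$ that generate subgroups of class at most $c$ are the solutions of the equations $w(x,y)=1$, where $w$ runs over the left-normed commutators of weight $c+1$. These equations are real analytic. So either their solution set has measure zero, or they hold on the whole component.

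Consider the second case. Word maps on the tangent group $\mathfrak g\rtimes G$ are the differentials of word maps on $G$. Hence $w(au,bv)=1$ in $\mathfrak g\rtimes G$ for all $u,v\in\mathfrak g$. By Lemma~\ref{l-unip} the elements $a$ and $b$ act unipotently on $\mathfrak g$. They also preserve an inner product, so they act trivially and therefore centralize $G_0$. The representatives $a,b$ were arbitrary. Thus almost every pair generating a nilpotent subgroup lies in $C_G(G_0)\times C_G(G_0)$, which gives the required bound.

In the general case, by the Peter--Weyl theorem the closed normal subgroups $K$ for which $G/K$ is a Lie group have trivial intersection. This family is closed under finite intersections, and $G_0K/K$ is the identity component of $G/K$. By the above, the subgroup $D_K=\{g\in G\mid [G_0,g]\leq K\}$ is open of index at most $P_2(G)^{-1/2}$. Since $D_K\cap D_L=D_{K\cap L}$, a subgroup $D_K$ of largest index is contained in all the others, and so equals $C_G(G_0)$.
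\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main}]
Let $G$ be a compact Engel group. Then $P_2(G)=1$ by Theorem~\ref{t-wzm}, so $G_0$ is central by Lemma~\ref{l-conn}. The quotient $G/G_0$ is uniformly locally nilpotent by Theorem~\ref{t-prof}, and hence so is $G$. If the $2$-generator subgroups of $G$ have class at most $k$, then $G$ is $k$-Engel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-prob}]
An open Engel subgroup $U$ is locally nilpotent by Theorem~\ref{t-wzm}, and then $P_n(G)\geq|G:U|^{-n}$ for all $n$.

Conversely, let $G$ be often nilpotent. By Theorem~\ref{t-profprob} the group $G/G_0$ has an open $k$-Engel subgroup $U/G_0$. The subgroup $U\cap C_G(G_0)$ is then $(k+1)$-Engel, and it is open by Lemma~\ref{l-conn}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-sink}]
If (a) or (b) holds, then by \cite[Theorem~1.2]{ks-right} or \cite[Theorem~1.2]{ks-left}, respectively, there is a finite normal subgroup $N$ with $G/N$ locally nilpotent. By Theorem~\ref{t-main} the group $G/N$ is $k$-Engel for some $k$, which gives (c). Conversely, the finite subgroup in (c) is both a left and a right Engel sink of every element.
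\end{proof}

Finally, we give the promised short proof of the theorem of Peng and Yang.

\begin{corollary}[Peng and Yang \cite{pe-ya}]\label{c-exp}
Every compact periodic group has finite exponent.
\end{corollary}

\begin{proof}
Such a group is profinite \cite[(28.20)]{he-ro}. By \cite[Theorem~1]{wil83} it has a finite series of closed normal subgroups in which each factor is a pro-$p$ group for some prime $p$ or a Cartesian power of a finite simple group. So it suffices to consider a periodic pro-$p$ group $G$. This group is locally finite by \cite{ze92}, and hence locally nilpotent. By Theorem~\ref{t-main} its $2$-generator subgroups have class at most some number $k$.

By Theorem~\ref{t-baire} there are a number $q$ and a coset $aN$ of an open normal subgroup consisting of elements of order dividing $q$. For $x\in N$ the subgroup $\langle a,ax\rangle$ has class at most $k$ and is generated by elements of order dividing $q$, so its exponent divides $q^k$. Thus $x^{q^k}=1$ for all $x\in N$, and $G$ has finite exponent.
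\end{proof}

\begin{thebibliography}{99}

\bibitem{bu-me} R. G. Burns and Yu. Medvedev, A note on Engel groups and local nilpotence, \emph{J. Austral. Math. Soc. Ser. A} \textbf{64} (1998), 92--100.

\bibitem{hall} M. Hall, Jr., \emph{The theory of groups}, Macmillan, New York, 1959.

\bibitem{htv} I. de las Heras, T. Toti, and M. Vannacci, Engel probability in wreath products of $p$-groups, preprint, 2026, arXiv:2607.11605.

\bibitem{he-ro} E. Hewitt and K. A. Ross, \emph{Abstract harmonic analysis}, Vol.~II, Springer, Berlin, 1970.

\bibitem{ks-left} E. I. Khukhro and P. Shumyatsky, Compact groups with countable Engel sinks, 2019, arXiv:1908.11637.

\bibitem{ks-right} E. I. Khukhro and P. Shumyatsky, Compact groups in which all elements have countable right Engel sinks, arXiv preprint, April 2020.

\bibitem{med} Yu. Medvedev, On compact Engel groups, \emph{Israel J. Math.} \textbf{135} (2003), 147--156.

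\bibitem{pe-ya} D. Peng and J. Yang, Finite exponent for periodic profinite groups, preprint, 2026, arXiv:2612.17142.

\bibitem{rob} D. J. S. Robinson, \emph{A course in the theory of groups}, 2nd ed., Springer, New York, 1996.

\bibitem{wil83} J. S. Wilson, On the structure of compact torsion groups, \emph{Monatsh. Math.} \textbf{96} (1983), 57--66.

\bibitem{wi-ze} J. S. Wilson and E. I. Zelmanov, Identities for Lie algebras of pro-$p$ groups, \emph{J. Pure Appl. Algebra} \textbf{81} (1992), 103--109.

\bibitem{ze92} E. I. Zelmanov, On periodic compact groups, \emph{Israel J. Math.} \textbf{77} (1992), 83--95.

\bibitem{ze17} E. I. Zelmanov, Lie algebras and torsion groups with identity, \emph{J. Comb. Algebra} \textbf{1} (2017), 289--340.

\bibitem{ko-ze} E. I. Zelmanov and A. I. Kostrikin, A theorem on sandwich algebras, \emph{Trudy Mat. Inst. Steklov.} \textbf{183} (1990), 106--111.

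\end{thebibliography}
\end{document}
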